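\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\cP}{\mathcal{P}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{NLC-2 graph recognition and isomorphism in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
NLC-width is a close relative of clique-width. Limouzy, de Montgolfier and Rao showed how to recognise graphs of NLC-width at most two, and to test their isomorphism, in $O(n^2m)$ time. We solve both problems in deterministic $O(n+m)$ time, by computing a canonical NLC-2 expression. The main tool applies to every fixed width: a linear-time algorithm that computes an expression of bounded width for any graph of bounded rank-width. The best previous algorithm for this task takes $n^{1+o(1)}+O(m)$ time.
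\end{abstract}

\section{Introduction}

NLC-width, due to Wanke~\cite{Wanke}, counts the labels needed to build a graph by joins and relabellings. It is bounded on the same graph classes as clique-width~\cite{CER} and rank-width~\cite{OS}. On these classes every property expressible in monadic second-order logic can be tested in linear time, once an expression of bounded width is known~\cite{CMR}.

Finding the expression is the difficult part. Deciding whether the clique-width is at most $92$ is NP-complete~\cite{Balaban}, although a factor-two approximation takes quadratic time for each fixed width~\cite{Kwon}. For fixed rank-width, decomposition algorithms have gone from cubic~\cite{HO} to quadratic time~\cite{FK}, and then to the bound $O(n\,2^{\sqrt{\log n}\log\log n}+m)$ of Korhonen and Soko{\l}owski~\cite{KS}.

For the class NLC-2, Johansson~\cite{Johansson} gave an $O(n^4\log n)$ recognition algorithm. Limouzy, de Montgolfier and Rao~\cite{LMR} obtained $O(n^2m)$ for both recognition and isomorphism. Almost linear recognition can be deduced from~\cite{KS} and Lemmas~\ref{lem:free} and~\ref{lem:joh} below. For isomorphism we know of no improvement: the later algorithms for bounded rank-width~\cite{GS,GN} and for clique-width three~\cite{DER} have larger time bounds.

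In this paper we bring both problems down to $O(n+m)$, the size of the input. Given any graph, our algorithm either rejects it or returns an NLC-2 expression, and two graphs get the same expression exactly when they are isomorphic (Theorem~\ref{th:main}). The algorithm is deterministic, but its constants are very large. We do not settle the exact recognition of NLC-$k$ for $k\ge3$.

Section~\ref{sec:reco} shows that, for every fixed $k$, a graph of rank-width at most $k$ can be given an expression of bounded width in linear time (Theorem~\ref{th:expr}). Unlike the decomposition in~\cite{KS}, ours does not have optimal width, and the coefficient of $m$ depends on $k$. It suffices, however, to remove the need for a given expression in~\cite{CMR}, and NLC-2 recognition follows.

Section~\ref{sec:iso} deals with isomorphism and builds on the framework of~\cite{LMR}. There, a prime graph has $O(n)$ candidate labellings, each decomposed in $O(nm)$ time. We single out a bounded number of labellings in an isomorphism-invariant way, and decompose each of them in linear time.

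\section{Preliminaries}

Graphs $G=(V,E)$ are simple, have $n$ vertices and $m$ edges, and are given by adjacency lists. We use a RAM with words of $O(\log n)$ bits. We write $N(v)$ for the neighbourhood of $v$, and $X+v$, $X-v$ for $X\cup\{v\}$, $X\setminus\{v\}$. A vertex \emph{distinguishes} two others if it is adjacent to exactly one of them. The \emph{classes} of $X\subseteq V$ are the classes of the relation $N(u)\setminus X=N(v)\setminus X$ on $X$. Two sets \emph{overlap} if they meet and neither contains the other. A family without overlapping members is \emph{laminar}. A construction is \emph{invariant} if it commutes with isomorphisms.

\paragraph{NLC-$k$ classes.}
An \emph{NLC-$k$ expression} builds a graph with a labelling $l:V\to\{1,\dots,k\}$ from single labelled vertices by two operations. For $S\subseteq\{1,\dots,k\}^2$, the graph $G_1\times_S G_2$ is the disjoint union of $G_1$ and $G_2$, plus the edges $uv$ with $u$ in $G_1$, $v$ in $G_2$ and $(l(u),l(v))\in S$. The operation $\rho_R$ applies a map $R$ to all labels. A graph is \emph{NLC-$k$} if it has such an expression. A labelled graph, or its labelling, is \emph{$\rho$-free} if no $\rho_R$ is needed.

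An \emph{$S$-cut} of $X\subseteq V$ is an ordered partition $(A,B)$ of $X$ into non-empty sets such that $u\in A$ and $v\in B$ are adjacent exactly when $(l(u),l(v))\in S$. A \emph{cut} is an $S$-cut for some $S$. Restricting an expression to a subset in one direction, and using induction in the other, gives:

\begin{lemma}\label{lem:free}
A labelled graph is $\rho$-free if and only if every set of at least two vertices has a cut.
\end{lemma}

\paragraph{Modular decomposition.}
A \emph{module} is a set with one class. A graph is \emph{prime} if $n\ge4$ and its only modules are $V$ and the singletons. The modules that overlap no module form the \emph{modular decomposition tree}. Taking one vertex in each child of an internal node gives the \emph{characteristic graph} of that node, which is edgeless, complete or prime. The tree and the characteristic graphs have total size $O(n+m)$ and are computable in linear time~\cite{MS}.

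\begin{lemma}[\cite{Johansson}]\label{lem:joh}
A graph is NLC-2 if and only if each prime characteristic graph of its modular decomposition has a $\rho$-free $2$-labelling.
\end{lemma}

\paragraph{Splits and bi-joins.}
A bipartition $\{X,Y\}$ of $V$ is a \emph{split} if the vertices of $X$ that have a neighbour in $Y$ all have the same neighbours in $Y$. A \emph{co-split} is a split of the complement $\overline G$. The bipartition is a \emph{bi-join} if any two vertices of $X$ have equal or complementary neighbourhoods in $Y$. A member of a family of bipartitions is \emph{strong} if no other member divides both of its sides. In a tree with leaf set $V$, the \emph{branches} at a node are the subsets of $V$ separated by deleting that node.

\begin{theorem}[\cite{CE,Cunningham,MR}]\label{th:tree}
Consider the splits of a connected graph, or the bi-joins of a graph. There is a unique tree with leaf set $V$ and no node of degree two whose edges correspond to the strong members of the family. Each internal node is of one of two sorts.
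\begin{itemize}
\item \emph{Degenerate}: every bipartition of its branches gives a member. For splits, take in each branch a vertex with a neighbour outside the branch; these vertices induce a clique or a star. For bi-joins, take any vertex in each branch; these induce a complete bipartite graph or a disjoint union of two cliques, one part being possibly empty.
\item \emph{Prime} (that is, not degenerate): every member has a side contained in a single branch.
\end{itemize}
\end{theorem}

\paragraph{Rank-width.}
The \emph{cut-rank} $f(X)$ is the rank over $\mathrm{GF}(2)$ of the adjacency matrix between $X$ and $V\setminus X$. So $X$ has at least $f(X)$ and at most $2^{f(X)}$ classes. The function $f$ is symmetric and submodular~\cite{OS}, hence
\begin{equation}\label{eq:posi}
f(X\setminus Y)+f(Y\setminus X)\le f(X)+f(Y).
\end{equation}
A graph has \emph{rank-width} at most $k$ if $V$ is the leaf set of a tree of maximum degree at most three in which the sides of every edge have cut-rank at most $k$. NLC-$k$ graphs have rank-width at most $k$, because the vertex set of a subexpression has at most $k$ classes.

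\paragraph{Monadic second-order logic.}
MSO formulas quantify over vertices and sets of vertices. They may use adjacency and a fixed number of given vertex sets. \emph{Definable} means definable by a fixed MSO formula.

\begin{theorem}[\cite{FFG}]\label{th:ffg}
Fix an MSO formula, possibly with free element and set variables. Its satisfying assignments in a binary tree labelled from a fixed alphabet can be listed in time linear in the size of the tree plus the size of the output.
\end{theorem}

\section{Recognition in linear time}\label{sec:reco}

In this section $k\ge1$ is fixed, and $O(\cdot)$ hides functions of $k$. We maintain a partition $\cP$ of $V$, initially into singletons, and write $\nu$ for its number of parts. A \emph{$\cP$-set} is a union of parts. Each round merges small groups of parts and shrinks $\nu$ by a constant factor, in the manner of Bodlaender's tree-width algorithm~\cite{Bodlaender}. No merge is ever undone.

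\subsection{Merging titanic sets}

\begin{definition}[Layout]
A \emph{layout} of $\cP$ is a tree of maximum degree at most three, with the parts placed on distinct leaves, such that every edge having at least two parts on each side has sides of cut-rank at most $k$. Some leaves may be empty.
\end{definition}

\begin{definition}[Titanic set]
A non-empty $\cP$-set $X$ is \emph{titanic} if it is not the union of three $\cP$-sets, possibly empty, each of cut-rank less than $f(X)$.
\end{definition}

Titanic sets come from Robertson and Seymour~\cite{RS}, and Hlin\v en\'y and Oum~\cite{HO} used them to construct rank-decompositions. The next two lemmas adapt these known ideas. We give proofs because we must merge sets whose cut-rank exceeds $k$.

\begin{lemma}\label{lem:cutup}
A non-empty $\cP$-set $X$ can be partitioned into at most $3^{f(X)}$ titanic sets.
\end{lemma}
\begin{proof}
If $X$ is not titanic, write it as a union of three $\cP$-sets of smaller cut-rank, with least total size. Suppose that two of them, $Y$ and $Y'$, meet. By~\eqref{eq:posi} we can replace $Y$ by $Y\setminus Y'$, or $Y'$ by $Y'\setminus Y$, without increasing its cut-rank. This contradicts minimality. So the three sets are disjoint, and induction on $f(X)$ applies.
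\end{proof}

\begin{lemma}\label{lem:merge}
If $\cP$ has a layout and $X$ is titanic, then the partition obtained by merging $X$ into one part has a layout.
\end{lemma}
\begin{proof}
We may assume $X\ne V$. Call a $\cP$-set $Y\subseteq X$ \emph{big} if $Y\neq\emptyset$ and $f(Y')\ge f(X)$ for all $\cP$-sets $Y'$ with $Y\subseteq Y'\subseteq X$. Supersets of big sets within $X$ are big. As $X$ is titanic, among any three $\cP$-sets with union $X$ one is big.

Call a side of a tree edge big if its intersection with $X$ is big. Every edge has a big side. Choose an edge $e$ and a big side of it whose subtree is minimal, and let $z$ be the end of $e$ on that side. Remove the parts of $X$ from the tree. If $z$ is a leaf, place $X$ on $z$. Otherwise the at most two subtrees beyond $z$ are not big, so both sides of $e$ are big. In that case subdivide $e$ and attach there a new leaf carrying $X$.

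Take an edge of the new tree with at least two parts on each side. Its side away from $X$ is $B\setminus X$, where $B$ is a side of an old edge. By construction $X\setminus B$ is big. In particular it is non-empty, so the old edge also had at least two parts on each side. By~\eqref{eq:posi},
\[ f(B\setminus X)\le f(B)+f(X)-f(X\setminus B)\le f(B)\le k. \qedhere\]
\end{proof}

Together the two lemmas show that any $\cP$-set $X$ with more than $3^{f(X)}$ parts lets us reduce $\nu$. Such sets are plentiful, by the following standard partition of a tree (proved in the appendix).

\begin{lemma}\label{lem:regions}
Suppose that $\cP$ has a layout and $\nu\ge s\ge2$. Then $V$ can be partitioned into at most $4\nu/s$ $\cP$-sets, called \emph{regions}, each with at most $3s$ parts and cut-rank at most $2k$.
\end{lemma}

\subsection{Finding sets to merge}

The algorithm knows neither the layout nor the regions, so it has to find substitutes for the regions. Put
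\[ q=4^k,\qquad K=q(2q+1),\qquad w=2^K,\qquad s=16\cdot18^K,\qquad h=3sw. \]
Every part will have cut-rank at most $K$. We keep one \emph{representative} in each class of each part, so at most $w$ per part. Let $H$ be the graph induced by the representatives. Passing from $G$ to $H$ only deletes repeated rows and columns from the matrix of a $\cP$-set. Hence cut-ranks and classes of $\cP$-sets can be computed in $H$. In this subsection all vertices and neighbourhoods are taken in $H$, unless $G$ is mentioned.

Let $d_1\ge\dots\ge d_n$ be the degrees of $G$. Assume $\nu\ge24s$, and let $t=d_{\lceil\nu/(24s)\rceil}$. A vertex is \emph{heavy} if its degree in $G$ exceeds $t$, and \emph{light} otherwise. There are at most $\nu/(24s)$ heavy vertices, and the round never reads their adjacency lists. For a light vertex $v$, let $L(v)$ be its set of light neighbours and $M(v)$ its set of heavy neighbours.

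We describe $L(v)$ by its small difference from another neighbourhood. Such descriptions by near-twins are a familiar way to encode dense graphs; see for instance~\cite{BDPST,DK}.

\begin{definition}[Templates]
Start with $\emptyset$ as the only \emph{template}. Scan the light vertices, and make $L(v)$ a new template whenever $|L(v)\sd C|>h$ for all existing templates $C$. After the scan, let $C(v)$ be the template that minimises $|L(v)\sd C|$, the earliest one in case of a tie. Put $D(v)=L(v)\sd C(v)$, so that $|D(v)|\le h$.
\end{definition}

A \emph{hub} is a vertex that lies in $D(v)$ for more than $24shw$ vertices $v$. Since $H$ has at most $w\nu$ vertices, there are at most $\nu/(24s)$ hubs. Let $D'(v)$ be $D(v)$ without its hubs. Let $\Gamma$ be the graph on $\cP$ in which two parts are adjacent if one contains a light vertex $v$ and the other meets $D'(v)$. The maximum degree of $\Gamma$ is bounded.

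\begin{definition}[Profiles and pieces]
The \emph{profile} of a light vertex $v$ in a $\cP$-set $Y\ni v$ is
\[ \bigl(M(v),\ C(v),\ D(v)\setminus D'(v),\ D'(v)\setminus Y\bigr). \]
If $Y$ has only light vertices, its \emph{key} is the set of their profiles in $Y$. Such a set $Y$ is a \emph{piece} if it has at most $3s$ parts, is connected in $\Gamma$, and has a key of size at most $K$.
\end{definition}

The profile of $v$ in $Y$ determines the neighbours of $v$ outside any given superset of $Y$. Consequently, \emph{a union of pieces with the same key has at most $K$ classes, and so cut-rank at most $K$}.

\begin{algo}[One round]\label{algo:round}\leavevmode
\begin{enumerate}
\item Compute all pieces and group them by key.
\item Select a maximal family of disjoint pieces with more than $3^K$ parts each.
\item For each key, start with an empty \emph{bundle} and scan the pieces that have this key and at most $3^K$ parts. Add a piece to the bundle if it is disjoint from the bundle and from all selected sets. Whenever the bundle has more than $3^K$ parts, select it and start a new one. Discard the unfinished bundle at the end of the scan.
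\item Partition each selected set into at most $3^K$ titanic sets, and merge each of these into one part.
\end{enumerate}
\end{algo}

Selected sets are disjoint, have at most $3s$ parts, and have cut-rank at most $K$. Step~4 uses the partition from the proof of Lemma~\ref{lem:cutup}, so the new parts also have cut-rank at most $K$.

Call a region \emph{clean} if it contains no heavy vertex and no hub. The point of the next lemma is that $K$ does not depend on $s$.

\begin{lemma}\label{lem:profiles}
The key of a clean region $X$ has size at most $K$.
\end{lemma}
\begin{proof}
The region has at most $h$ vertices and at most $q$ classes. Two vertices $u,v$ of one class satisfy $|L(u)\sd L(v)|\le h$, so at most $q$ templates were created by vertices of $X$. The vertices outside $X$ have at most $q$ different neighbourhoods in $X$. Counting the empty template too, the templates $C$ have at most $2q+1$ different traces $C\cap X$.

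Let $u,v$ be in the same class of $X$, and suppose that $C(u)$ and $C(v)$ have the same trace. The number $|L(x)\sd C(u)|-|L(x)\sd C(v)|$ then depends only on $L(x)\setminus X$, so it is the same for $x=u$ and $x=v$. Since ties are broken consistently, $C(u)=C(v)$. Hence the pair formed by the class of $v$ and the template $C(v)$ takes at most $q(2q+1)=K$ values on $X$.

This pair determines $D(v)\setminus X$. As all heavy vertices and hubs lie outside $X$, it determines the whole profile of $v$ in $X$.
\end{proof}

\begin{lemma}\label{lem:progress}
If $\cP$ has a layout, then Algorithm~\ref{algo:round} reduces the number of parts by at least $\nu/(18s^2)$, and the new partition has a layout.
\end{lemma}
\begin{proof}
A titanic set stays titanic when a disjoint set is merged. So the second assertion follows from repeated use of Lemma~\ref{lem:merge}.

We claim that every clean region $X$ with more than $18^K$ parts meets a selected set. Suppose not. If $Y$ is a component of $\Gamma[X]$, then $D'(v)\setminus Y=D'(v)\setminus X$ for all $v\in Y$. So the key of $Y$ is a subset of the key of $X$, and $Y$ is a piece by Lemma~\ref{lem:profiles}. By maximality in step~2, each component has at most $3^K$ parts. There are thus more than $6^K$ components, and more than $3^K$ of them share a key. None of these meets a bundle that is eventually selected. So each was added to, or rejected because it met, the discarded bundle for that key. But this bundle has at most $3^K$ parts, a contradiction.

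At most $\nu/(12s)$ regions are not clean, and they cover at most $\nu/4$ parts. Regions with at most $18^K$ parts cover at most $18^K\cdot4\nu/s=\nu/4$ parts. The claim therefore applies to at least $\nu/(6s)$ regions. A selected set meets at most $3s$ regions, so at least $\nu/(18s^2)$ sets are selected. Each of them loses at least one part in step~4.
\end{proof}

\begin{lemma}\label{lem:time}
Algorithm~\ref{algo:round}, including the update of the representatives, runs in $O((t+1)\nu)$ time, whether or not $\cP$ has a layout.
\end{lemma}

The proof is in the appendix. Each light vertex has only $O(t+1)$ templates to try, and each of them is tested in constant time.

\subsection{NLC decomposition of graphs of bounded rank-width}

\begin{theorem}\label{th:expr}
For every $k$ there are a constant $k'$ and a deterministic $O(n+m)$-time algorithm that, given a graph, either returns an NLC-$k'$ expression of size $O(n)$ for it, or correctly reports that its rank-width exceeds $k$.
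\end{theorem}
\begin{proof}
Run Algorithm~\ref{algo:round} while $\nu\ge24s$, and then merge all remaining parts. Reject if a round removes fewer than $\nu/(18s^2)$ parts. If the rank-width is at most $k$, the initial partition has a layout, and Lemma~\ref{lem:progress} shows that we never reject.

For each part $P$ keep an expression of $G[P]$ whose final labels correspond to the classes of $P$. To merge at most $24s$ parts, first give them disjoint sets of labels. Then combine them by operations $\times_S$, reading $S$ from the edges between representatives, and relabel according to the classes of the new part. This uses at most $k'=24sw$ labels and $O(n)$ operations overall. The final merge takes $O(n+m)$ time.

It remains to add up the bounds of Lemma~\ref{lem:time}. The values of $\nu$ decrease geometrically, so their sum is $O(n)$. In a round with $j=\lceil\nu/(24s)\rceil$ we have
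\[ t\nu\le24s\,j\,d_j\le48s\sum_{j/2<a\le j}d_a . \]
An index $a$ occurs in this sum only if $12sa\le\nu<48sa$, which holds in a bounded number of rounds. So the sum of $t\nu$ over all rounds is $O(\sum_a d_a)=O(m)$.
\end{proof}

\begin{corollary}\label{cor:mso}
On graphs of rank-width at most $k$, the satisfying assignments of a fixed MSO formula can be listed in time $O(n+m+z)$, where $z$ is the size of the output. The formula may use a linear order of $V$ chosen by the algorithm.
\end{corollary}
\begin{proof}
View the expression of Theorem~\ref{th:expr} as a labelled tree, and order its leaves from left to right. This order is definable in the tree. So is adjacency, by following the labels of two leaves up to their lowest common ancestor, as in~\cite{CMR}. Apply Theorem~\ref{th:ffg}.
\end{proof}

\subsection{NLC-2 recognition}

\begin{theorem}\label{th:reco}
NLC-2 graphs can be recognised in $O(n+m)$ time. For each fixed $k$, so can the graphs that have a $\rho$-free $k$-labelling.
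\end{theorem}
\begin{proof}
Graphs with a $\rho$-free $k$-labelling have rank-width at most $k$, and are defined by an MSO sentence by Lemma~\ref{lem:free}. Run the algorithm of Theorem~\ref{th:expr} and, unless it rejects, evaluate the sentence on its output. For NLC-2, do this with $k=2$ on each prime characteristic graph, and use Lemma~\ref{lem:joh}.
\end{proof}

\section{Isomorphism in linear time}\label{sec:iso}

The expression of Theorem~\ref{th:expr} is not invariant. We use it only to evaluate formulas that define invariant objects. The idea of defining canonical decompositions in MSO with an auxiliary order is due to Courcelle~\cite{Courcelle}.

\begin{lemma}\label{lem:laminar}
On NLC-2 graphs, the inclusion tree of a definable laminar family of non-empty sets can be computed in $O(n+m)$ time. So can any definable property of its members, and any definable binary relation that holds for $O(n)$ pairs of members.
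\end{lemma}
\begin{proof}
Add $V$ and the singletons to the family. Name $\{a\}$ by $(a,a)$. Name any other member $F$ by $(a,b)$, where $a=\min F$ and $b$ is the least vertex of $F$ outside the child containing $a$. Then $F$ is the smallest member containing $a$ and $b$. The parent relation and the required relations become definable relations on names, with $O(n)$ tuples. List them by Corollary~\ref{cor:mso}, and match equal names by radix sort.
\end{proof}

\subsection{Canonical decomposition of a $\rho$-free prime graph}

In this subsection $G$ is prime and $l$ is a $\rho$-free $2$-labelling. A set is \emph{mixed} if it contains both labels. A non-empty set $X$ is an \emph{$l$-module} if vertices of $X$ with equal labels have the same neighbours outside $X$. Non-empty intersections of $l$-modules are $l$-modules, and so are the sides of a cut of an $l$-module. As $G$ and $\overline G$ are connected and $V$ has a cut, $V$ is mixed. By primality, every other $l$-module with at least two vertices is mixed as well.

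\begin{lemma}[\cite{LMR}, Section 3.1]\label{lem:lmr}
Let $X$ be an $l$-module with an $S$-cut. There is a unique partition $F_1,\dots,F_p$ of $X$ with the following property. If $S$ is a symmetric relation, the $S$-cuts of $X$ are all the ordered bipartitions into unions of the $F_i$. Otherwise the $F_i$ have a unique order in which the $S$-cuts are the pairs $(F_1\cup\dots\cup F_i,\ F_{i+1}\cup\dots\cup F_p)$ with $1\le i<p$.
\end{lemma}

The hypothesis in~\cite{LMR} is that every module of $G[X]$ with only one label is a singleton. It holds here, since such a module is an $l$-module. Each $F_i$ is an $l$-module. No $F_i$ has an $S$-cut, for this would extend to an $S$-cut of $X$ dividing $F_i$.

We modify the decomposition tree of~\cite{LMR} so that its essential nodes have a description without recursion.

\begin{definition}[Stiff set]
A vertex $v$ is \emph{removable} in $X$ if $X=\{v\}$ or $(\{v\},X-v)$ is a cut of $X$. Its \emph{type} is $(l(v),b_1,b_2)$, where $b_j=1$ if $v$ has a neighbour labelled $j$ in $X$, and $b_j=0$ otherwise. A non-empty set without removable vertices is \emph{stiff}.
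\end{definition}

A vertex removable in $X$ is removable in every subset containing it. Two removable vertices of an $l$-module have different types, since otherwise they would form a module of $G$.

The tree $T(G,l)$ has root $V$. The children of a node $X$ with $|X|\ge2$ are defined as follows.
\begin{itemize}
\item If $X$ is not stiff, let $v$ be its removable vertex of lexicographically least type. The children are $\{v\}$ and $X-v$, in this order. The node is marked with $S=\{(l(v),j):b_j=1\}$.
\item If $X$ is stiff, mark it with the first $S$, in a fixed order, for which it has an $S$-cut. The children are the sets $F_i$ of Lemma~\ref{lem:lmr}. They are ordered if $S$ is not symmetric, and unordered otherwise.
\end{itemize}
Leaves keep their labels. The tree is invariant, has $O(n)$ nodes, and describes a $\rho$-free expression of $(G,l)$.

\begin{lemma}\label{lem:stiff}
The stiff nodes of $T(G,l)$ are exactly the stiff $l$-modules that overlap no stiff $l$-module.
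\end{lemma}
\begin{proof}
Let $W$ be a stiff $l$-module, and let $X$ be the lowest node containing it. No vertex removable in $X$ belongs to $W$, so $X$ is stiff. Let $S$ be its mark and $F_1,\dots,F_p$ its children. Let $F_a$ and $F_b$ be the first and last children that meet $W$, so $a<b$.

The $l$-modules $W\cap F_a$ and $W\cap F_b$ are not singletons, because $W$ is stiff. So they are mixed. A vertex of $F_a\setminus W$ is joined according to $S$ to the mixed set $W\cap F_b$, hence to all of $W$. Since $(F_a\setminus W,F_a\cap W)$ cannot be an $S$-cut, $F_a\subseteq W$. Likewise $F_b\subseteq W$. If $S$ is symmetric, any child meeting $W$ can be placed first, so $W$ is a union of children; reorder them to be consecutive. If $S$ is not symmetric, a vertex of $F_i$ with $a<i<b$ distinguishes the vertices of the other label in $F_a$ from those in $F_b$, so it belongs to $W$. In both cases
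\[ W=F_a\cup\dots\cup F_b. \]
In particular, no node of the tree overlaps a stiff $l$-module.

Now suppose $W\ne X$. Reversing the order and transposing $S$ if necessary, assume $b<p$. The $l$-module $W'=F_b\cup\dots\cup F_p$ overlaps $W$, and it suffices to show that it is stiff. Note that $F_p$ is mixed, since $X$ is stiff. If $v\in F_b$ were removable in $W'$, it would be joined to $F_b-v$ as it is to $F_p$, giving an $S$-cut of $F_b$. The same argument excludes $v\in F_p$. Finally let $v\in F_i$ with $b<i<p$. If $S$ is symmetric, we can place $F_i$ last. If not, $v$ distinguishes two equally labelled vertices of $F_b$ and $F_p$. So no vertex is removable in $W'$.
\end{proof}

\begin{theorem}\label{th:labelled}
The tree $T(G,l)$ can be computed in $O(n+m)$ time.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:stiff} the stiff nodes are definable, and so are their marks. The children of a stiff node are its maximal subsets that no $S$-cut divides. They are definable, as is their successor relation when they are ordered. Lemma~\ref{lem:laminar} computes all of this. What remains are the sequences of single removals that start at $V$ or at a child of a stiff node. These are found from the degrees in linear time (see the appendix).
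\end{proof}

\subsection{Canonical labellings of a prime NLC-2 graph}

In this subsection $G$ is an unlabelled prime NLC-2 graph. It may have $\Omega(n)$ $\rho$-free labellings, and we look for an invariant non-empty set $\Lambda(G)$ of boundedly many. If $n\le7$ we take them all. So assume $n\ge8$.

\begin{definition}[Good $2$-bimodule]
A \emph{$2$-module} is a non-empty set $X\ne V$ with at most two classes. It is \emph{sound} if $G[X]$, labelled by its classes, is $\rho$-free. A \emph{$2$-bimodule} is a bipartition of $V$ into $2$-modules. It is \emph{good} if both sides are sound, and \emph{proper} if neither is a singleton.
\end{definition}

Good $2$-bimodules were introduced in~\cite{LMR}. By primality, a $2$-module with at least two vertices has exactly two classes. It follows that a cut of $V$ in any $\rho$-free labelling gives a good $2$-bimodule. Conversely, a good $2$-bimodule \emph{induces} four $\rho$-free labellings, obtained by labelling each side by its classes. For a proper $2$-bimodule, the $2\times2$ adjacency matrix between the classes has distinct rows and distinct columns. So it is a split, a co-split or a bi-join.

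\begin{lemma}\label{lem:sound}
A $2$-module $Z$ contained in a sound $2$-module $X$ is sound.
\end{lemma}
\begin{proof}
Each class of $Z$ lies in a class of $X$. So the class labelling of $X$ restricts to a class labelling of $Z$ or to a constant. In the first case we are done. In the second, every subset of $Z$ of size at least two has a bipartition with all edges or no edges across. Then every labelling of $Z$ is $\rho$-free.
\end{proof}

\paragraph{Graphs with a good proper $2$-bimodule.}
Take the first of the three families (splits, co-splits, bi-joins) that contains a good proper $2$-bimodule, and consider its tree from Theorem~\ref{th:tree}. Complementation preserves soundness, so we only discuss splits and bi-joins. Call an internal node \emph{good} if some bipartition of its branches gives a good proper member of the family.

\begin{lemma}\label{lem:subtree}
The good nodes induce a non-empty subtree, and all their branches are sound.
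\end{lemma}
\begin{proof}
Every member comes from a bipartition of the branches at some node~\cite{CE}, so there is a good node. A branch at a good node is a $2$-module inside a sound $2$-module, and Lemma~\ref{lem:sound} applies. Consider an edge on the path between two good nodes. Each of its sides lies in a branch at one of them, and is therefore sound. Its ends are internal, so it gives a good proper member, and both ends are good.
\end{proof}

\begin{lemma}\label{lem:primenode}
At a good prime node, at most five branches are not singletons.
\end{lemma}
\begin{proof}
Since the node is prime and good, it has a branch $X_0$ such that $Y=V\setminus X_0$ is sound. Label $Y$ by its classes and fix a $\rho$-free expression of $G[Y]$. If $U$ is the vertex set of a subexpression, equally labelled vertices of $U$ have the same neighbours in $V\setminus U$. Suppose that $X_1,\dots,X_5$ are further branches that are not singletons. We find a member of the family each of whose sides meets two branches, contrary to Theorem~\ref{th:tree}.

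\emph{Splits.} As $X_i$ is not a module, it contains a vertex $y_i$ with $N(y_i)\subseteq X_i$. These vertices have no neighbour in $X_0$, so they have the same label, say $2$. Take a minimal subexpression containing at least two of $y_1,y_2,y_3$. Its vertex set $U$ contains exactly two, say $y_1$ and $y_2$. These have no common neighbour, so no vertex of $U$ labelled $2$ has a neighbour outside $U$. Thus $\{U,V\setminus U\}$ is a split. Its sides meet $X_1,X_2$ and $X_0,X_3$ respectively.

\emph{Bi-joins.} Each $X_i$ contains a pair $x_i,y_i$ with complementary neighbourhoods outside $X_i$. They differ on $X_0$, so we may assume $l(x_i)=1$ and $l(y_i)=2$. Let $(A,B)$ be a cut of $Y$. If $A$ contains two of the pairs, every vertex outside $A$ distinguishes one of these pairs, and hence distinguishes the two labels of $A$. Then $\{A,V\setminus A\}$ is the required bi-join, since $V\setminus A=X_0\cup B$. The same holds for $B$.

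Otherwise the cut separates at least three pairs, and we may assume $x_1,x_2\in A$ and $y_1,y_2\in B$. Let $z\notin X_1\cup X_2$. If $z\notin A$, it does not distinguish $x_1$ from $x_2$. If $z\in A$, it does not distinguish $y_1$ from $y_2$, so again it does not distinguish $x_1$ from $x_2$. Hence $X_1\cup X_2$ is a side of the required bi-join.
\end{proof}

We attach to each good node a non-empty set of $\rho$-free labellings.
\begin{itemize}
\item At a prime node, take the labellings induced by the good $2$-bimodules $\{X,V\setminus X\}$, where $X$ is a branch and not a singleton. There are at most $20$.
\item At a degenerate node for splits, give label $1$ exactly to the vertices with a neighbour outside their branch, as in~\cite{LMR}. The branches are sound and are joined along a clique or a star. So they can be assembled with $\times_\emptyset$ and $\times_{\{(1,1)\}}$.
\item At a degenerate node for bi-joins, take the labellings that obey one of two rules: vertices of different branches are adjacent exactly when their labels are equal, or exactly when their labels differ. The rule and one label determine all labels, so there are at most four. Each labels the branches by their classes, and so is $\rho$-free. To see that one exists, label the vertices chosen in Theorem~\ref{th:tree} by their parts, and extend to each branch by its classes.
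\end{itemize}
Let $\Lambda(G)$ be the union of these sets over the one or two central nodes of the subtree of good nodes. It is invariant and has at most $40$ elements.

\paragraph{Graphs without a good proper $2$-bimodule.}
Now the set $R$ of vertices $r$ such that $V-r$ is sound is non-empty. It can be large, but we will find at most two invariant vertices in it. For $r\in R$, let $l_r$ be the labelling of $G-r$ in which label $1$ marks $N(r)$. An \emph{$r$-cut} is a cut $(A,B)$ of $V-r$ under $l_r$. We write $A_i$ and $B_i$ for the vertices of $A$ and $B$ labelled $i$.

\begin{lemma}\label{lem:forms}
Both sides of an $r$-cut $(A,B)$ are mixed. If $A+r$ is a $2$-module, then $B\cap R=\emptyset$. Up to exchanging $A$ and $B$, the edges between $A$ and $B$ are:
\begin{enumerate}
\item[(a)] all pairs, or no pair; or
\item[(b)] the pairs in $A\times B_2$; or
\item[(c)] the pairs in $A_2\times B_2$; or
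\item[(d)] all pairs except those in $A_1\times B_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both $A$ and $B$ are $2$-modules, and are sound by Lemma~\ref{lem:sound}. If $|A|=1$, then $\{A+r,B\}$ is good and proper, and similarly if $|B|=1$. So both sides have at least two vertices, and are mixed by primality.

Suppose that $A+r$ is a $2$-module. It is not sound, as $\{A+r,B\}$ is proper. By Lemma~\ref{lem:sound} it lies in no set $V-r'$ with $r'\in R$, so $B\cap R=\emptyset$. Moreover $A_1$ and $A_2$ have the same neighbours in $B$. Otherwise a class labelling of $A+r$ would extend $l_r$ on $A$, with $r$ removable, and $A+r$ would be sound.

If $A_1$ or $A_2$ had neighbourhood $B_1$ in $B$, as $r$ does, then $A+r$ would be a $2$-module, and hence a module by the previous paragraph. So no row of the matrix between $(A_1,A_2)$ and $(B_1,B_2)$ is $(1,0)$. By symmetry no column is. The six remaining matrices are those listed.
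\end{proof}

Let $R_a,R_b,R_c,R_d$ be the sets of $r\in R$ that have an $r$-cut of the corresponding form. Their union is $R$. Complementing $G$ exchanges $R_c$ and $R_d$.

\begin{lemma}\label{lem:ab}
$|R_a|\le1$ and $|R_b|\le2$.
\end{lemma}
\begin{proof}
In form (a), both $A+r$ and $B+r$ are $2$-modules, so $R=\{r\}$.

In form (b), $A+r$ is a $2$-module, so $R-r\subseteq A$. Also, every vertex of $B$ distinguishes $r$ from each vertex of $A$. Suppose that $r,r',r''\in R_b$ are distinct, and let $(A,B)$ and $(A',B')$ be cuts of form (b) for $r$ and $r'$. A vertex of $B\cap B'$ would distinguish every two of $r,r',r''$, which is impossible. So $B\subseteq A'$ and $B'\subseteq A$. By the first inclusion, a vertex of $B$ distinguishes $B'_1$ from $B'_2$. By the second, it does not.
\end{proof}

\begin{lemma}\label{lem:c}
If $R_c\ne\emptyset$, then $G[R_c]$ has exactly one or two isolated vertices.
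\end{lemma}
\begin{proof}
For $r,r'\in R_c$ we write $(A,B)$ and $(A',B')$ for arbitrary cuts of form (c), with sides named so that $r'\in B$ and $r\in B'$.

Suppose first that $r,r',r''\in R_c$ are distinct and pairwise non-adjacent. Then $r',r''\in B_2$ and $r,r''\in B'_2$. Choose $a_i\in A_i$ and $a'_i\in A'_i$ for $i=1,2$. Among $r,r',r''$, the vertex $a'_1$ is adjacent only to $r'$. Being adjacent to neither $r$ nor $r''$, it lies in $B_2$, and so it is adjacent to $a_2$. Symmetrically, $a_1$ is adjacent to $a'_2$. But $a'_2$ is adjacent to both $r$ and $r''$, so it lies in $B_1$ and has no neighbour in $A$. This contradiction shows that there are at most two isolated vertices.

It remains to find an isolated vertex when $R_c$ contains adjacent vertices $r,r'$. Here $r'\in B_1$ and $r\in B'_1$. So $r$ has no neighbour in $A'$ and $r'$ has none in $A$, which gives
\[ A'\subseteq A_2\cup B_2,\qquad A\subseteq A'_2\cup B'_2. \]
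Thus $A_1\subseteq B'_2$, and all edges between $A_1$ and $A'_2$ are present. As $A_1$ has no neighbour in $B$, we get $A'_2\subseteq A_2$, and by symmetry $A'_2=A_2$. Now $A_1$ and $A_2$ are modules of $G$, hence singletons. We have shown:
\begin{quote}
$(*)$ if $r\in R_c$ has a neighbour in $R_c$, then every $r$-cut of form (c) has a side of size two.
\end{quote}
Write $A_1=\{x\}$, $A'_1=\{x'\}$ and $A_2=A'_2=\{a\}$. Then $N(x)=\{r,a\}$, $N(x')=\{r',a\}$ and $N(a)=B_2+x$. Label $G-a$ by giving label $1$ to $N(a)$. The neighbours of $r$ are $x$ and all other vertices labelled $2$. So $(\{r,x\},B)$ is a cut, and on $B$ the labelling is $l_r$ with the labels exchanged. Hence $a\in R$.

Symmetrically, the neighbours of $r'$ are $x'$ and all other vertices labelled $2$. So $\{r,x,r',x'\}$ is a side of an $a$-cut of form (c), whose sides have sizes $4$ and $n-5\ge3$. Thus $a\in R_c$, and $a$ is isolated in $G[R_c]$ by $(*)$.
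\end{proof}

Consider, in this order, the sets $R_a$ and $R_b$, the set of isolated vertices of $G[R_c]$, and the set of isolated vertices of $\overline G[R_d]$. By Lemmas~\ref{lem:ab} and~\ref{lem:c}, each has at most two elements and one is non-empty. Let $\Lambda(G)$ consist of the labellings induced by $\{\{r\},V-r\}$, for $r$ in the first non-empty set.

\begin{theorem}\label{th:lambda}
Given a prime NLC-2 graph $G$, an invariant non-empty set $\Lambda(G)$ of at most $128$ $\rho$-free $2$-labellings can be computed in $O(n+m)$ time.
\end{theorem}
\begin{proof}
Only the running time remains to be checked. Soundness is definable by Lemma~\ref{lem:free}, so Corollary~\ref{cor:mso} decides which case applies. Statements about $\overline G$ are evaluated on $G$ with adjacency negated.

In the first case, fix a vertex $v_0$. The sides of strong members that avoid $v_0$ form a definable laminar family. Its non-singleton members $F$ correspond to the internal nodes of the tree of Theorem~\ref{th:tree}, the branches being $V\setminus F$ and the children of $F$. Lemma~\ref{lem:laminar} gives this tree and its good nodes. We find the central good nodes by stripping leaves. Given the set $F$ of such a node, the labellings attached to it are definable.

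In the second case $\Lambda(G)$ is definable directly. In both cases the output has size $O(n)$, so Corollary~\ref{cor:mso} lists it in linear time.
\end{proof}

\subsection{Canonical expression of an NLC-2 graph}

\begin{theorem}\label{th:main}
There is a deterministic $O(n+m)$-time algorithm that decides whether a graph is NLC-2 and, if it is, returns an NLC-2 expression of size $O(n)$ for it. Two NLC-2 graphs get the same expression if and only if they are isomorphic. In particular, isomorphism of NLC-2 graphs can be tested, and an isomorphism found, in $O(n+m)$ time.
\end{theorem}
\begin{proof}
Recognition is Theorem~\ref{th:reco}. For an accepted graph, we turn the modular decomposition tree into a directed acyclic graph. Leaves stand for a vertex labelled $1$. A node with an edgeless or complete characteristic graph is marked with $S=\emptyset$ or $S=\{1,2\}^2$, and keeps its unordered children. A node with a prime characteristic graph $G^*$ becomes a \emph{choice node}, whose unordered children are the roots of the trees $T(G^*,l)$ for $l\in\Lambda(G^*)$. A leaf labelled $i$ in such a tree becomes the operation ``relabel everything with $i$'', and points to the node of the module it represents. By Theorems~\ref{th:labelled} and~\ref{th:lambda}, this structure is invariant, has size $O(n)$, and is built in $O(n+m)$ time.

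The \emph{term} of a node consists of its mark and the terms of its children. These form a sequence if the children are ordered, and a multiset otherwise; the mark records which. Order terms by height, then by mark, then lexicographically by the terms of the children, with multisets sorted. The ranks of all nodes in this order can be computed in $O(n)$ time (see the appendix).

Now traverse the structure from its root. At a choice node follow just one child of least rank. Elsewhere visit all children, in their given order or by increasing rank, and read a node marked $S$ as an iterated $\times_S$. Each node of the modular decomposition is visited once, and we obtain an NLC-2 expression of the graph. It depends only on the term of the root, so isomorphic graphs get equal expressions. Conversely, if two expressions are equal, matching their leaves in order gives an isomorphism.
\end{proof}

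{\small
\begin{thebibliography}{99}
\bibitem{AHU} A.~V. Aho, J.~E. Hopcroft and J.~D. Ullman. \emph{The Design and Analysis of Computer Algorithms}. Addison-Wesley, 1974.
\bibitem{Balaban} J.~Balab\'an. Clique-width is para-NP-complete. arXiv:2612.33509, 2026.
\bibitem{BF} M.~A. Bender and M.~Farach-Colton. The LCA problem revisited. In \emph{LATIN}, 2000.
\bibitem{Bodlaender} H.~L. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. \emph{SIAM J. Comput.} 25, 1996.
\bibitem{BDPST} \'E.~Bonnet, J.~Duron, M.~Pilipczuk, M.~Soko{\l}owski and S.~Toru\'nczyk. Time-optimal APSP and matrix multiplication in classes of linear neighborhood complexity. arXiv:2608.25212, 2026.
\bibitem{Courcelle} B.~Courcelle. The monadic second-order logic of graphs XVI: Canonical graph decompositions. \emph{Log. Methods Comput. Sci.} 2, 2006.
\bibitem{CER} B.~Courcelle, J.~Engelfriet and G.~Rozenberg. Handle-rewriting hypergraph grammars. \emph{J. Comput. Syst. Sci.} 46, 1993.
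\bibitem{CMR} B.~Courcelle, J.~A. Makowsky and U.~Rotics. Linear time solvable optimization problems on graphs of bounded clique-width. \emph{Theory Comput. Syst.} 33, 2000.
\bibitem{Cunningham} W.~H. Cunningham. Decomposition of directed graphs. \emph{SIAM J. Algebraic Discrete Methods} 3, 1982.
\bibitem{CE} W.~H. Cunningham and J.~Edmonds. A combinatorial decomposition theory. \emph{Canad. J. Math.} 32, 1980.
\bibitem{DER} B.~Das, M.~K. Enduri and I.~V. Reddy. Polynomial-time algorithm for isomorphism of graphs with clique-width at most three. arXiv:1506.01695, 2015.
\bibitem{DK} J.~Dreier and C.~Kuske. Near-linear time computation of Welzl orders on graphs with linear neighborhood complexity. arXiv:2602.14625, 2026.
\bibitem{FFG} J.~Flum, M.~Frick and M.~Grohe. Query evaluation via tree-decompositions. \emph{J. ACM} 49, 2002.
\bibitem{FK} F.~V. Fomin and T.~Korhonen. Fast FPT-approximation of branchwidth. In \emph{STOC}, 2022.
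\bibitem{GN} M.~Grohe and D.~Neuen. Canonisation and definability for graphs of bounded rank width. arXiv:1901.10330, 2019.
\bibitem{GS} M.~Grohe and P.~Schweitzer. Isomorphism testing for graphs of bounded rank width. In \emph{FOCS}, 2015.
\bibitem{HO} P.~Hlin\v en\'y and S.~Oum. Finding branch-decompositions and rank-decompositions. \emph{SIAM J. Comput.} 38, 2008.
\bibitem{Johansson} \"O.~Johansson. NLC$_2$-decomposition in polynomial time. \emph{Int. J. Found. Comput. Sci.} 11, 2000.
\bibitem{KSB} J.~K\"arkk\"ainen, P.~Sanders and S.~Burkhardt. Linear work suffix array construction. \emph{J. ACM} 53, 2006.
\bibitem{KS} T.~Korhonen and M.~Soko{\l}owski. Almost-linear time parameterized algorithm for rankwidth via dynamic rankwidth. In \emph{STOC}, 2024. arXiv:2402.12364.
\bibitem{Kwon} O.~Kwon. An FPT 2-approximation algorithm for clique-width. arXiv:2612.33245, 2026.
\bibitem{LV} G.~M. Landau and U.~Vishkin. Fast string matching with $k$ differences. \emph{J. Comput. Syst. Sci.} 37, 1988.
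\bibitem{LMR} V.~Limouzy, F.~de Montgolfier and M.~Rao. NLC-2 graph recognition and isomorphism. In \emph{WG}, 2007. arXiv:cs/0703013.
\bibitem{MS} R.~M. McConnell and J.~P. Spinrad. Modular decomposition and transitive orientation. \emph{Discrete Math.} 201, 1999.
\bibitem{MR} F.~de Montgolfier and M.~Rao. The bi-join decomposition. \emph{Electron. Notes Discrete Math.} 22, 2005.
\bibitem{OS} S.~Oum and P.~Seymour. Approximating clique-width and branch-width. \emph{J. Combin. Theory Ser. B} 96, 2006.
\bibitem{RS} N.~Robertson and P.~D. Seymour. Graph minors X. Obstructions to tree-decomposition. \emph{J. Combin. Theory Ser. B} 52, 1991.
\bibitem{Wanke} E.~Wanke. $k$-NLC graphs and polynomial algorithms. \emph{Discrete Appl. Math.} 54, 1994.
\end{thebibliography}
}

\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{subsection}{0}

\subsection{Proof of Lemma~\ref{lem:regions}}

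Root the layout at a leaf. Repeatedly detach a minimal rooted subtree that carries at least $s$ parts; it carries at most $2s$. When fewer than $s$ parts remain, join the remainder to the last detached subtree. This gives $p\le\nu/s$ subtrees, each with between $s$ and $3s$ parts. If $p=1$ we are done.

Otherwise let $T'$ be the smallest subtree containing the $p-1$ deleted edges. Every edge of $T'$ has at least $s\ge2$ parts on each side, so its sides have cut-rank at most $k$. The tree $T'$ has at most $p$ leaves, hence fewer than $p$ nodes of degree three. Delete also the three edges at each such node. At most $4p$ components remain. A component that carries a part meets $T'$ in a path, so it is incident with at most two deleted edges. The parts outside it thus form a union of at most two sets of cut-rank at most $k$. By symmetry and submodularity, the parts inside it have a union of cut-rank at most $2k$. \qed

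\subsection{Proof of Lemma~\ref{lem:time}}

The degrees and the adjacency lists of $G$ are sorted once, before the first round. In each round, number the at most $w\nu$ representatives consecutively, keeping their order. For a light vertex $v$, one scan of its list in $G$ gives the sorted lists $L(v)$ and $M(v)$ in $O(t+1)$ time.

\textbf{Comparing neighbourhoods.} Concatenate the lists $L(v)$ into a word of length $O((t+1)\nu)$ over integers of value $O(\nu)$. After linear preprocessing, the length of the longest common prefix of two suffixes is available in constant time~\cite{KSB,BF}. We compare $L(u)$ and $L(v)$ by the jumping technique of Landau and Vishkin~\cite{LV}. Jump over their common prefix. The smaller of the next two entries belongs to $L(u)\sd L(v)$, where an exhausted list reads as $+\infty$. Record this entry, skip it, and repeat. After at most $h+1$ jumps we have either computed $L(u)\sd L(v)$ or found that its size exceeds $h$.

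\textbf{Templates.} Let $L(u)$ be a non-empty template with $|L(u)\sd L(v)|\le h$. If $|L(v)|>h$, then $L(u)$ contains one of the first $h+1$ entries of $L(v)$. If $|L(v)|\le h$, then $L(u)$ still meets $L(v)$, because $|L(u)|>h$. In both cases $u\in L(x)$ for one of the first at most $h+1$ entries $x$ of $L(v)$. So it is enough to test $\emptyset$ and at most $(h+1)t$ vertices $u$. One pass creates the templates and a second finds all $C(v)$ and $D(v)$, each in $O(t+1)$ time per vertex.

\textbf{Pieces.} The hubs and the graph $\Gamma$ are found in $O(\nu)$ time. Represent templates by their indices. Lexicographic sorting~\cite{AHU} replaces the first three entries of each profile by an integer of value $O(\nu)$, in total time $O((t+1)\nu)$. Since $\Gamma$ has bounded degree, its connected sets of at most $3s$ parts can be listed in $O(\nu)$ time. Their keys are words of bounded length, and are grouped by radix sort. Steps~2 and~3 take $O(\nu)$ time, by marking the parts in use.

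\textbf{Merging.} A selected set has boundedly many representatives, each with at most $t$ neighbours. Gaussian elimination on these sorted lists gives the cut-ranks of all its $\cP$-subsets in $O(t+1)$ time. The partition into titanic sets is then found in constant time. Comparing the same lists gives the classes of the new parts, and we keep one old representative in each. \qed

\subsection{Computing the removals in Theorem~\ref{th:labelled}}

Let $F$ be $V$ or a child of a stiff node. The removals that start at $F$ end at a single vertex or at a stiff node. In the latter case that node is already known, as the largest stiff node contained in $F$. Let $F^\circ$ be $F$ without this stiff node, if there is one, and $F$ otherwise. The sets $F^\circ$ are pairwise disjoint.

Number the vertices so that all the sets $F$ are intervals. For each $v\in F^\circ$, one scan of its adjacency list gives the numbers $e_1(v),e_2(v)$ of its neighbours in $F$ with labels $1,2$. The number of vertices of each label in $F$ comes from prefix sums. For each of the eight types $(i,b_1,b_2)$, list the vertices of $F^\circ$ labelled $i$ in lexicographic order of $(e_1,e_2)$. Coordinate $j$ is sorted decreasingly if $b_j=1$ and increasingly otherwise. One radix sort builds the lists for all $F$ together.

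Let $X\subseteq F$ be the current set, and update $e_j(v)$ to count neighbours in $X$. A removal changes $e_j$ by the same amount at all remaining vertices with a given label. So four offsets maintain these numbers, and the lists stay sorted. A vertex $v$ is removable exactly when each $e_j(v)$ is either $0$ or the number of vertices labelled $j$ in $X-v$. These are the extreme possible values. Hence a removable vertex, which necessarily lies in $F^\circ$, heads the list of its type. It has no tie there, because removable vertices have distinct types.

Each removal is therefore found by inspecting eight list heads, and is carried out in constant time with doubly linked lists. The total time is $O(n+m)$. \qed

\subsection{Ranking the terms in Theorem~\ref{th:main}}

We adapt the tree isomorphism algorithm of~\cite{AHU}. Process the nodes by increasing height. Each node has a word, made of its mark and one letter per child. Once the nodes of some height have been ranked, scan them by increasing rank. Each writes a letter in the word of each of its parents: in its own position if the parent is ordered, and in the next free position otherwise. The words of unordered nodes are thus sorted automatically.

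The letter written is the value of a counter attached to the height of the parent. This counter is increased whenever a child of a new rank writes to that height. So, among the words of one height, letters compare as the terms of the children do. Apart from the boundedly many marks, the alphabet is no larger than the total length of these words. They can therefore be sorted lexicographically in time linear in their total length~\cite{AHU}, and equal words receive equal ranks. Summing over all heights gives $O(n)$. \qed

\end{document}
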